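\documentclass[a4paper,12pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Soliton resolution for generic Benjamin--Ono type equations]{Soliton Resolution for Generic Hamiltonian Equations of Benjamin--Ono Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hamiltonian equations on the line obtained by replacing the cubic potential of the Benjamin--Ono equation by a general function $F(\Pi u)$, where $\Pi$ is the Szeg\H{o} projector. For a dense $G_\delta$ set of potentials, in a space which contains the Benjamin--Ono potential, we prove soliton resolution along a set of times of density one: every solution which is bounded in the energy space splits into traveling waves and a remainder which is small in $L^p$, $2<p<\infty$. No integrability, smallness, decay or spectral assumption is needed. The main step is a classification theorem. For a dense set of smooth potentials, a solution which leaves no mass outside some cone is a traveling wave or a free wave. For these potentials, every collision of solitons is inelastic.
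\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Benjamin--Ono equation
\begin{equation}\label{BO}
\partial_tu-\partial_x|D|u+\partial_x(u^2)=0 \tag{BO}
\end{equation}
goes back to the study of internal waves in deep stratified fluids \cite{Benjamin,DavisAcrivos,Ono}; see \cite{KleinSaut} for a survey. It is globally well-posed in $H^s(\R)$ for $s>-\frac12$ \cite{KLV}. Much of its long time dynamics is now understood, thanks to G\'erard's explicit formula \cite{Gerard}. Gassot, G\'erard and Miller \cite{GGM} proved that regular and localized data resolve into solitons and radiation. Further classes of data were treated by Gassot and G\'erard \cite{GG} and by Pan and Tian \cite{PT1,PT2}, while Badreddine, Killip and Vi\c{s}an \cite{BKV} described all $L^2$ solutions in windows moving at constant speed. G\'erard and He \cite{GH} extended the formula to the whole Benjamin--Ono hierarchy. They deduced that each eigenvalue of the Lax operator produces a soliton in the long time limit, and they classified the traveling waves of every flow.

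All these results depend on the Lax pair. However, \eqref{BO} is only the first term of an expansion whose next terms are nonlinear and nonlocal \cite{CGK}, and the soliton resolution conjecture predicts that integrability should not matter \cite{Soffer,Tao}. Without integrability, the main large data results concern energy-critical wave equations, in the radial case \cite{DKM,JL} or along a sequence of times \cite{DJKM}. For non-integrable equations of Benjamin--Ono or Korteweg--de Vries type, the results known to us concern solutions close to solitons \cite{MM1,MM2}, solutions with mass below or near that of the ground state \cite{gKdV}, and defocusing equations, which have no solitons \cite{CLS}. The basic obstruction is the lack of a classification of the large solutions which do not radiate. Breathers exist for some equations, and Komech \cite{Komech} conjectured that solitary waves are the only limit states for \emph{generic} ones.

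In this paper we prove a form of this conjecture for equations of Benjamin--Ono type. We first classify the solutions which do not radiate, for a dense set of Hamiltonians. We then deduce soliton resolution, along a set of times of density one, for a dense $G_\delta$ set of Hamiltonians and for solutions of any size.

\subsection{Notation}
We write $D=-\ii\partial_x$ and $\langle f,h\rangle=\int_\R f\bar h\,dx$. The Szeg\H{o} projector is $\Pi=\mathbf 1_{[0,\infty)}(D)$, and $H^s_+=\Pi H^s(\R)$, $L^2_+=H^0_+$. A real function $u\in L^2$ is determined by $\psi=\Pi u=\frac12(u+\ii\mathrm Hu)$, where $\mathrm H$ is the Hilbert transform. To a potential $F:\C\to\R$ we associate the Hamiltonian
$$
E_F(u)=\langle D\psi,\psi\rangle-\int_\R F(\psi)\,dx .
$$
In terms of $\psi$, the equation $\partial_tu=\partial_x\nabla E_F(u)$ reads
\begin{equation}\label{eq}
\partial_t\psi=\ii D^2\psi-\partial_x\Pi g(\psi),\qquad g:=\partial_{\bar z}F .
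\end{equation}
The choice $F(z)=\frac13(z+\bar z)^3$ gives \eqref{BO}. Other functions of $z+\bar z$ give the generalized Benjamin--Ono equations.

For $2<q<\infty$, let $\mathcal Y_q$ be the space of $F\in C^1(\C,\R)$ such that $F(0)=0$ and
$$
\|F\|_{\mathcal Y_q}:=\sup_{z\neq0}\frac{|\nabla F(z)|}{|z|+|z|^{q-1}}<\infty .
$$
Let $F\in\mathcal Y_q$. A \emph{bounded solution} on an interval $I$ is a function $\psi\in L^\infty(I,H^{1/2}_+)$ which satisfies \eqref{eq} in the sense of distributions. Then $g(\psi)\in L^\infty(I,L^2)$, so $\psi$ is Lipschitz with values in $H^{-2}$ and continuous with values in $L^2$. Uniqueness for the Cauchy problem is never used. A \emph{traveling wave} is a solution $Q(x-ct)$, that is,
\begin{equation}\label{tw}
DQ+cQ=\Pi g(Q),\qquad Q\in H^{1/2}_+,\quad c\in\R .
\end{equation}

Fix an even function $\chi_0\in C_c^\infty((-2,2),[0,1])$ equal to $1$ on $[-1,1]$, and set $\chi_1(\xi)=\chi_0(\xi)-\chi_0(2\xi)\geq0$. The letters $\lambda,\mu,\Lambda$ denote powers of $2$, and
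$$
P_{\le\lambda}=\chi_0(D/\lambda),\qquad P_{>\lambda}=1-P_{\le\lambda},\qquad P_\lambda=\chi_1(D/\lambda).
$$
In estimates, $N$ is an arbitrarily large exponent, on which the constants may depend.

\subsection{Soliton resolution}
We call a Fr\'echet space $\mathcal X$ of potentials \emph{admissible} if, for some $q$, there are continuous inclusions
$$
C_c^\infty(\C\setminus\{0\},\R)\subset\mathcal X\subset\mathcal Y_q ,
$$
and the first one is dense. Here are two examples with $q=4$. In both, density follows by cutting off near $0$ and near infinity.
\begin{itemize}
\item[(a)] Fix $0\le\alpha<1$. Take the functions $F\in C^2(\C)\cap C^\infty(\C\setminus\{0\})$ with $F(0)=0$, $\nabla F(0)=0$, and such that $\nabla^2F$ is $o(|z|^\alpha)$ at $0$ and $o(|z|^2)$ at infinity. The seminorms are $\sup|\nabla^2F|/(|z|^\alpha+|z|^2)$ and the $C^k$ norms on compact subsets of $\C\setminus\{0\}$. This space contains the potential of \eqref{BO}.
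\item[(b)] Take the functions $F\in C^\infty(\C)$ which vanish to infinite order at $0$ and satisfy $\nabla^kF=o(|z|^3)$ at infinity for $k\geq1$. The seminorms are $\sup|\nabla^kF|/(1+|z|^3)$, $k\ge1$.
\end{itemize}
When $q=4$, every datum in $H^{1/2}_+$ generates a bounded solution on $\R$; see Lemma~\ref{existence} in the Appendix.

\begin{theorem}[Soliton resolution for generic potentials]\label{main}
Let $\mathcal X$ be admissible. There is a dense $G_\delta$ subset $\mathcal G\subset\mathcal X$ with the following property. Let $F\in\mathcal G$ and let $\psi$ be a bounded solution of \eqref{eq} on $[0,\infty)$. Then there is a measurable set $\mathcal B\subset[0,\infty)$ with
$$
\lim_{T\to\infty}\frac{|\mathcal B\cap[0,T]|}{T}=0
$$
such that every sequence $t_n\to\infty$ outside $\mathcal B$ has a subsequence along which the following holds. There are $J\in\{0,1,\dots,\infty\}$, nonzero solutions $(Q_j,c_j)$ of \eqref{tw} and points $x_{j,n}$, indexed by the integers $1\le j\le J$, such that $|x_{j,n}-x_{k,n}|\to\infty$ for $j\ne k$,
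$$
\psi(t_n+t,x_{j,n}+x)\longrightarrow Q_j(x-c_jt)\quad\text{in }C_{\rm loc}(\R,L^2_{\rm loc}),
$$
and, for every $2<p<\infty$,
\begin{equation}\label{resolution}
\lim_{J'\to J}\ \limsup_{n\to\infty}\Big\|\psi(t_n)-\sum_{j=1}^{J'}Q_j(\cdot-x_{j,n})\Big\|_{L^p(\R)}=0 .
\end{equation}
When $J$ is finite, the first limit means $J'=J$.
\end{theorem}

\begin{remark}
The decomposition holds on the whole line, with no restriction on the number, the speeds or the stability of the traveling waves. If $E_F(u(t))$ stays below a negative constant, then $J\geq1$. Indeed $|F(z)|\le\varepsilon|z|^2+C_\varepsilon|z|^q$ for every $\varepsilon>0$, so $\|\psi(t)\|_{L^q}$ is then bounded from below.
\end{remark}

\begin{remark}
Theorem~\ref{main} does not give the strongest form of the conjecture. We do not show that $\mathcal B$ can be taken empty, that the profiles are independent of the subsequence, or that the remainder is a free wave. The theorem says nothing about a prescribed potential, nor about the nowhere dense subspace of potentials which depend only on $z+\bar z$. The proof uses the freedom to perturb $F$ in both variables $u$ and $\mathrm Hu$. Finally, in example (a), a generic potential is smooth away from $0$ but has only finite regularity at $0$.
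\end{remark}

\subsection{Classification of confined solutions}
The following notion is modeled on the nonradiative solutions of Duyckaerts, Kenig and Merle \cite{DKM}. As the speed of propagation is infinite, we allow cones of any aperture.

\begin{definition}
A bounded solution $\psi$ on $\R$ is \emph{confined} if, for some $V\geq1$,
\begin{equation}\label{confined}
\lim_{t\to\pm\infty}\int_{|x|\ge V|t|}|\psi(t,x)|^2\,dx=0 .
\end{equation}
\end{definition}

Given $\rho>0$, let $\A=\{z\in\C:\rho<|z|<2\rho\}$, and let $\mathcal E$ be the Fr\'echet space of smooth real functions on $\C$ supported in $\overline\A$.

\begin{theorem}[Classification of confined solutions]\label{class}
Let $\rho>0$, and let $F_*\in C_c^\infty(\C,\R)$ vanish for $|z|\le\rho$. For $G$ in a dense $G_\delta$ subset of $\mathcal E$, every confined solution of \eqref{eq} with $F=F_*+G$ is either a traveling wave, or a free wave $e^{\ii tD^2}\psi(0)$ with $|\psi|\le\rho$.
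\end{theorem}

\begin{remark}
A solution which is periodic in time up to a translation is confined. So is a solution which is asymptotic in $L^2$ to a finite sum of traveling waves both as $t\to-\infty$ and as $t\to+\infty$. Hence these equations have no breathers, and no elastic collisions of any number of solitons. Yet $F$ may coincide with the potential of \eqref{BO} for $2\rho\le|z|\le1/\rho$, with $\rho$ arbitrarily small.
\end{remark}

\begin{remark}
The proof has a geometric meaning. At each time, $x\mapsto\psi(t,x)$ is a curve in $\C$. If this curve sweeps across a small bump of $F$, the bump acts as a point source in space-time and emits waves of very high speed. A confined solution can neither emit nor receive such waves. For generic $F$, the part of the curve which lies in $\A$ therefore does not move, and $\partial_t\psi/\partial_x\psi$ is real there. Since $\psi$ is holomorphic in the upper half-plane, this forces $\psi$ to be a traveling wave.
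\end{remark}

\begin{remark}
Several ideas come from earlier work. The reduction of long time dynamics to a Liouville theorem follows Martel and Merle \cite{MM1}, and was used for \eqref{BO} near solitons by Kenig and Martel \cite{KM}. The destruction of breathers by a perturbation of the nonlinearity was studied for the sine-Gordon breathers in \cite{BMW,Denzler}. Statistical formulations of soliton resolution appear in \cite{Chatterjee}. The difference here is that the solution to be excluded is large, unknown, and allowed to depend on the perturbation.
\end{remark}

\subsection{Structure of the paper}
Section~\ref{secfar} shows that the nonlinear term of a confined solution vanishes far from the origin. Section~\ref{secsmooth} contains a smoothing estimate. In Section~\ref{secgeneric} we establish two generic properties of the potential, from which Theorem~\ref{class} is deduced in Section~\ref{secclass}. Theorem~\ref{main} is proved in Section~\ref{secres} by means of invariant measures. A linear estimate and the construction of bounded solutions are given in the Appendix.

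\section{Confined solutions outside a cone}\label{secfar}

In Sections \ref{secfar}--\ref{secclass}, the potential $F\in C_c^\infty(\C,\R)$ vanishes for $|z|\le\rho$. Thus $g$ is bounded and Lipschitz, and vanishes for $|z|\le\rho$. Confinement is preserved by space-time translations. It is also preserved by the \emph{reflection}
$$
\psi(t,x)\mapsto\overline{\psi(-t,-x)},\qquad F(z)\mapsto F(\bar z),
$$
which maps solutions to solutions. We set
$$
T_sf(t)=-\int_s^te^{\ii(t-\sigma)D^2}\partial_x\Pi f(\sigma)\,d\sigma,\qquad
K_\lambda(t,x)=\frac1{2\ii\pi}\int_0^\infty e^{\ii(x\xi+t\xi^2)}\xi\chi_1(\xi/\lambda)\,d\xi .
$$
Duhamel's formula becomes
\begin{equation}\label{duhamel}
P_\lambda\psi(t)=e^{\ii(t-s)D^2}P_\lambda\psi(s)+\int_s^tK_\lambda(t-\sigma)*g(\psi(\sigma))\,d\sigma .
\end{equation}
We have $K_\lambda(t,x)=\lambda^2K_1(\lambda^2t,\lambda x)$, and
\begin{equation}\label{kernel}
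|K_\lambda(t,x)|\lesssim\lambda^2(1+\lambda d+\lambda^2t)^{-N}\qquad\text{if }t\ge0\text{ and }d:=x+\tfrac12\lambda t\ge0 .
\end{equation}
Indeed, in the variable $\xi/\lambda\in[\frac12,2]$, the phase has first derivative at least $\lambda d+\frac12\lambda^2t$ and second derivative $2\lambda^2t$, so we may integrate by parts. The kernel of $e^{\ii tD^2}\Pi P_\lambda$ satisfies the same bound, with prefactor $\lambda$.

Our first lemma says that no high frequency wave comes from infinity or escapes to infinity.

\begin{lemma}\label{noincoming}
Let $\psi$ be a bounded solution satisfying \eqref{confined}, and let $\lambda\geq4V$. For every $(t,x)$ and both choices of sign,
$$
P_\lambda\psi(t,x)=\lim_{s\to\pm\infty}\int_s^t\int_\R K_\lambda(t-\sigma,x-y)\,g(\psi(\sigma,y))\,dy\,d\sigma .
$$
\end{lemma}

\begin{proof}
By reflection, it suffices to let $s\to-\infty$. The first term on the right of \eqref{duhamel}, at the point $x$, is the integral of $\psi(s,y)$ against a kernel whose $L^2$ norm does not depend on $s$. The contribution of $y\ge V|s|$ tends to $0$ by \eqref{confined}. For $y\le V|s|$, we have
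$$
x-y+\tfrac12\lambda(t-s)\ge(V|s|-y)+V|s|-O(1),
$$
so this contribution tends to $0$ by the kernel bound.
\end{proof}

Since $H^{1/2}$ is not contained in $L^\infty$, a small mass does not imply a small amplitude. The next proposition overcomes this difficulty. We use Strichartz estimates on intervals adapted to the frequency, as in \cite{KT}.

\begin{proposition}\label{far}
If $\psi$ is confined, there is $R$ such that $|\psi|\le\rho$ almost everywhere on
\begin{equation}\label{zones}
\{t\le1,\ x\ge R(1+|t|)\}\cup\{t\ge-1,\ x\le-R(1+|t|)\}.
\end{equation}
\end{proposition}

\begin{proof}
By reflection, we only consider the first region. Implicit constants depend only on $\rho$, $F$ and $\sup_t\|\psi(t)\|_{H^{1/2}}$. Let $\Lambda_0\geq4V$ be large compared with these constants. By \eqref{confined} and the continuity of $\psi$ in $L^2$,
$$
\sup_{t\le1}\|\psi(t)\|_{L^2(x\ge a/2-2Vt)}\longrightarrow0\qquad\text{as }a\to\infty .
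$$
We can therefore fix $a>0$ such that, with $Z(t)=[a-2Vt,\infty)$,
\begin{equation}\label{low}
\sup_{t\le1}\|P_{\le\Lambda_0}\psi(t)\|_{L^\infty(Z(t))}\le\rho/4 .
\end{equation}
It suffices to prove that $\mathcal T=\{t\le1:\|\psi(t)\|_{L^\infty(Z(t))}>\rho\}$ has measure zero.

Let $f(t)=\mathbf 1_{Z(t)}g(\psi(t))$. It vanishes for $t\le1$ outside $\mathcal T$. Since $g(\psi)$ is bounded in $H^{1/2}\cap L^\infty$, we have $\|f(t,\cdot+y)-f(t)\|_{L^2}\lesssim|y|^{1/2}$. Hence
\begin{equation}\label{besov}
\|P_\lambda f(t)\|_{L^2}\lesssim\lambda^{-1/2}\mathbf 1_{\mathcal T}(t),\qquad t\le1 .
\end{equation}
Let $\lambda\geq4V$, $\sigma\le t\le1$, $x\in Z(t)$ and $y\notin Z(\sigma)$. Then $x-y+\frac12\lambda(t-\sigma)\ge a-2V\sigma-y>0$, and \eqref{kernel} gives
\begin{equation}\label{inside}
\int_{-\infty}^t\int_{y\notin Z(\sigma)}|K_\lambda(t-\sigma,x-y)\,g(\psi(\sigma,y))|\,dy\,d\sigma\lesssim\lambda^{-1}.
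\end{equation}
We now prove by induction on $\Lambda\ge\Lambda_0$ that
\begin{equation}\label{induction}
\sup_{t\le1}\|P_{\le\Lambda}\psi(t)\|_{L^\infty(Z(t))}\le\rho/2 .
\end{equation}
The case $\Lambda=\Lambda_0$ follows from \eqref{low}.

Assume \eqref{induction}. Let $I\subset(-\infty,1]$ be a bounded interval and set $\theta=|\mathcal T\cap I|$. For $\lambda>\Lambda$, split $I$ into at most $1+\lambda\theta$ intervals $I_j$ with $|\mathcal T\cap I_j|\le1/\lambda$. On $I_j$, with left endpoint $s_j$, define
$$
v_\lambda(t)=e^{\ii(t-s_j)D^2}P_\lambda\psi(s_j)+T_{s_j}P_\lambda f(t).
$$
The Strichartz inequality $\|e^{\ii tD^2}v\|_{L^4_tL^\infty_x}\lesssim\|v\|_{L^2}$ and \eqref{besov} give $\|v_\lambda\|_{L^4(I_j,L^\infty)}\lesssim\lambda^{-1/2}$. Therefore
$$
\|v_\lambda\|_{L^4(I,L^\infty)}^4\lesssim\lambda^{-2}+\lambda^{-1}\theta .
$$
By \eqref{duhamel} and \eqref{inside}, $P_\lambda\psi(t)=v_\lambda(t)+O(\lambda^{-1})$ on $Z(t)$. As $\Lambda_0$ is large, \eqref{induction} shows that $\sum_{\lambda>\Lambda}\|v_\lambda(t)\|_{L^\infty}\ge\rho/4$ for $t\in\mathcal T\cap I$. Taking $L^4$ norms, we get $\theta\lesssim\Lambda^{-2}+\Lambda^{-1}\theta$. We absorb the last term. Since $I$ is arbitrary,
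\begin{equation}\label{Tsmall}
|\mathcal T|\lesssim\Lambda^{-2}.
\end{equation}

Next, Lemma~\ref{noincoming}, \eqref{besov}, \eqref{inside} and Bernstein's inequality yield, for $\lambda>\Lambda_0$ and $t\le1$,
$$
\|P_\lambda\psi(t)\|_{L^\infty(Z(t))}\lesssim\lambda^{-1}+\lambda|\mathcal T| .
$$
By \eqref{Tsmall}, the sum over $\Lambda_0<\lambda\le2\Lambda$ is $O(\Lambda_0^{-1})$, hence at most $\rho/4$. With \eqref{low}, this proves \eqref{induction} for $2\Lambda$. Thus \eqref{Tsmall} holds for all $\Lambda\ge\Lambda_0$, and $|\mathcal T|=0$.
\end{proof}

\begin{definition}
Let $R\geq1$ be an integer. A solution $\psi$ on $\R$ is \emph{$R$-confined} if $\sup_t\|\psi(t)\|_{H^{1/2}}\le R$, if \eqref{confined} holds with $V=R$, and if $|\psi|\le\rho$ almost everywhere on \eqref{zones}.
\end{definition}

Every confined solution is $R$-confined for some $R$. For $|t|\le1$, we then have $|\psi(t,x)|\le\rho$ when $|x|\ge2R$. Moreover, the high frequencies only remember the very recent past.

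\begin{lemma}\label{memory}
Let $\psi$ be $R$-confined, and let $\lambda$ be large enough in terms of $R$. Suppose $-1\le s\le t-\lambda^{-1/2}$, $t\le1$ and $|x|\le4R$. Then
\begin{equation}\label{past}
\int_{-\infty}^s\int_\R|K_\mu(t-\sigma,x-y)\,g(\psi(\sigma,y))|\,dy\,d\sigma\lesssim\mu^{-N}\qquad\text{for }\mu\ge\lambda,
\end{equation}
and, for almost every such $x$,
\begin{equation}\label{short}
P_{>\lambda}\psi(t,x)=T_sP_{>\lambda}g(\psi)(t,x)+O(\lambda^{-N}).
\end{equation}
The constants depend only on $N$, $R$ and $\|g\|_{L^\infty}$.
\end{lemma}

\begin{proof}
The integrand vanishes unless $y\le R(1+|\sigma|)$. Since $|\sigma|\le1+t-\sigma$ and $t-\sigma\ge\mu^{-1/2}$,
$$
x-R(1+|\sigma|)+\tfrac12\mu(t-\sigma)\ge-6R+(\tfrac12\mu-R)(t-\sigma)\ge0 .
$$
So \eqref{kernel} applies, with $d\ge R(1+|\sigma|)-y$ and $\mu^2(t-\sigma)\ge\mu^{3/2}$. This gives \eqref{past}. Summing over $\mu>\lambda$ and using Lemma~\ref{noincoming}, we obtain \eqref{short}.
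\end{proof}

\section{A smoothing estimate}\label{secsmooth}

In this section we show that confined solutions are smooth, with bounds which only involve the part of the nonlinearity seen in the recent past. The operator $T_s$ gains no regularity. However, at high frequency it acts like a Volterra operator in $x$ (Lemma~\ref{volterra} in the Appendix), so an exponential weight makes it small.

\begin{proposition}\label{smoothing}
Let $\psi$ be $R$-confined, $[a,b]\subset[-1,1]$, $0<\eta<b-a$ and $k\ge2$. Assume that
$$
g(\psi)=g_0(\psi)+h\quad\text{on }[a,b]\times\R,
$$
where $g_0$ is smooth and vanishes for $|z|\le\rho$, and $\|g_0\|_{C^{k+1}}+\|g\|_{L^\infty}\le M$. Assume that $h=0$ for $t<b'$, where $a\le b'\le b$, and set
$$
[h]=\int_\R\|h(\cdot,x)\|_{L^2(b',b)}\,dx+(b-b')^{1/2}\|h\|_{L^2((b',b)\times\R)} .
$$
Then, with $I=[a+\eta,b]$, for every $\lambda\geq1$,
\begin{equation}\label{smooth}
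\|P_{>\lambda}\psi\|_{L^2(I\times[-4R,4R])}+\|P_{>\lambda}g_0(\psi)\|_{L^2(I\times\R)}\le C\big(\lambda^{1-k}+[h]\big),
\end{equation}
where $C$ depends only on $k,R,M,\eta$.
\end{proposition}

\begin{proof}
We shall choose $\kappa\geq2$ in terms of $k,R,M$, and then $\lambda_0\ge\kappa^2$ large in terms of $\kappa,R,\eta$. Constants denoted by $C_0$ depend only on $k,R,M$. Constants denoted by $C$ may also depend on $\kappa$ and $\lambda_0$. It suffices to consider $\lambda\ge2\lambda_0$. For $\mu\ge\lambda_0$, set
$$
I_\mu=[a+\eta-3\mu^{-1/2},b]\subset[a,b],\qquad\|f\|_{\mu,L}=\|e^{\kappa x}f\|_{L^2(I_\mu\times[-L,L])} .
$$
The intervals $I_\mu$ decrease to $I$. We estimate
$$
\alpha_\lambda=\|P_{>\lambda}\psi\|_{\lambda,4R},\qquad\beta_\lambda=\|P_{>\lambda}g_0(\psi)\|_{\lambda/2,3R}
$$
in terms of each other.

\emph{The linear estimate.} The function $g_0(\psi)$ is bounded and supported in $|x|\le2R$. Hence
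\begin{equation}\label{tail}
|P_{>\lambda}g_0(\psi)|\le C\lambda^{-k}|x|^{-2}\qquad\text{for }|x|\ge3R .
\end{equation}
Let $s$ be the left endpoint of $I_{\lambda/2}$. Every $t\in I_\lambda$ satisfies $t-s\ge\lambda^{-1/2}$, so \eqref{short} applies. We estimate $T_sP_{>\lambda}g_0(\psi)$ by Lemma~\ref{volterra} on $[s,b]$, and $T_sP_{>\lambda}h$ by the same lemma on $[\max(s,b'),b]$. Note that $P_{>\lambda}$ is uniformly bounded for both norms in $[h]$. Young's inequality gives $\|e^{\kappa x}\int_x^\infty v\|_{L^2}\le\kappa^{-1}\|e^{\kappa x}v\|_{L^2}$. Therefore
\begin{equation}\label{alpha}
\alpha_\lambda\le\Big(\frac2\kappa+\frac{2e^{7\kappa R}}{\lambda}\Big)\beta_\lambda+C(\lambda^{-k}+[h])\le\frac3\kappa\beta_\lambda+C(\lambda^{-k}+[h]).
\end{equation}

\emph{The nonlinear estimate.} Let $\phi$ be bounded and rapidly decreasing, and let $\phi_\mu=\mu\phi(\mu\,\cdot)$ with $\mu\ge\lambda_0$. Splitting the convolution at $|y|=\mu^{-1/2}\le1/\kappa$, we find, for $L\le4R$,
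\begin{equation}\label{conv}
\|\phi_\mu*f\|_{\lambda/2,L}\le3\|\phi\|_{L^1}\|f\|_{\lambda/2,L+1/2}+C\mu^{-N}\sup_t\|f(t)\|_{L^2}.
\end{equation}
Let $v=P_{\le\lambda/2}\psi$. Since $|g_0(\psi)-g_0(v)|\le C_0|P_{>\lambda/2}\psi|$, \eqref{conv} gives
\begin{equation}\label{high}
\|P_{>\lambda}(g_0(\psi)-g_0(v))\|_{\lambda/2,3R}\le C_0\alpha_{\lambda/2}+C\lambda^{-k}.
\end{equation}
For $g_0(v)$ we use Meyer's telescoping sum \cite{Meyer},
$$
g_0(v)=g_0(P_{\le\lambda_0}\psi)+\sum_{\lambda_0<\mu\le\lambda/2}m_\mu P_\mu\psi,\qquad m_\mu=\int_0^1dg_0(P_{\le\mu/2}\psi+\theta P_\mu\psi)\,d\theta .
$$
For $j\geq1$ we have $\|\partial_x^jP_{\le\mu}\psi\|_{L^\infty}\lesssim\mu^j\|\psi\|_{H^{1/2}}$. Hence $|\partial_x^jm_\mu|\le C_0\mu^j$ for $0\le j\le k$. Moreover $\partial_x^jP_\mu\psi=\mu^j\phi_\mu*P_\mu\psi$ for a Schwartz function $\phi$ depending only on $j$, and $P_\mu=P_{>\mu/2}-P_{>\mu}$. The Leibniz rule and \eqref{conv} give
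$$
\|\partial_x^kg_0(v)\|_{\lambda/2,3R+1/2}\le C_0\sum_{\lambda_0\le\mu\le\lambda/2}\mu^k\alpha_\mu+C,\qquad\sup_t\|\partial_x^kg_0(v)\|_{L^2}\le C\lambda^k .
$$
Finally, $P_{>\lambda}g_0(v)=\lambda^{-k}\phi_\lambda*\partial_x^kg_0(v)$, where now $\hat\phi(\xi)=(1-\chi_0(\xi))/(\ii\xi)^k$. This $\phi$ is bounded and rapidly decreasing. Using \eqref{conv} again, together with \eqref{high}, we get
\begin{equation}\label{beta}
\beta_\lambda\le C_0\sum_{\lambda_0\le\mu\le\lambda/2}(\mu/\lambda)^k\alpha_\mu+C\lambda^{-k}.
\end{equation}

\emph{Conclusion.} Take $\kappa=6C_0$, where $C_0\geq1$ is the constant in \eqref{beta}. The sequence $w_\lambda=\lambda^{1-k}+[h]$ satisfies $\sum_{\mu\le\lambda/2}(\mu/\lambda)^kw_\mu\le w_\lambda$. So \eqref{alpha} and \eqref{beta} imply
$$
\frac{\alpha_\lambda}{w_\lambda}\le\frac12\max_{\lambda_0\le\mu\le\lambda/2}\frac{\alpha_\mu}{w_\mu}+C .
$$
As $\alpha_{\lambda_0}\le Cw_{\lambda_0}$, induction gives $\alpha_\lambda\le Cw_\lambda$, and then $\beta_\lambda\le Cw_\lambda$. In view of \eqref{tail}, this proves \eqref{smooth}.
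\end{proof}

\begin{corollary}\label{Cinfty}
Every confined solution $\psi$ belongs to $C^\infty(\R^2)$. Moreover $g(\psi)\in C^\infty(\R,H^N)$ for all $N$, and $\partial_t^j\psi\in C(\R,H^{-2j}_+)$ for all $j$.
\end{corollary}

\begin{proof}
By translation, it suffices to work on $I=[-\frac12,1]$. We apply Proposition~\ref{smoothing} with $h=0$ and $k$ arbitrary. With \eqref{conv}, it gives $\psi\in L^2(I,H^N(-3R,3R))$ and $g(\psi)\in L^2(I,H^N(\R))$ for all $N$. The equation then yields $\psi\in C(I,H^N(-3R,3R))$. If $\psi\in C^j(I,H^N(-3R,3R))$ for all $N$, then $g(\psi)\in C^j(I,H^N(\R))$, because $g(\psi)$ is supported in $|x|\le2R$. The equation gives one more time derivative, and we conclude by induction. The last assertion follows by differentiating \eqref{eq} in time.
\end{proof}

\section{Two generic properties of the potential}\label{secgeneric}

We now fix $\rho$ and $F_*$ as in Theorem~\ref{class}, and write $F=F_*+G$ with $G\in\mathcal E$. The first property forbids a confined solution to cross a given point transversally. It is the central step of the paper.

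Let $z_0\in\A$, and let $R,n\geq1$ be integers. We denote by $\mathcal N(z_0,R,n)$ the set of $G\in\mathcal E$ for which \eqref{eq} has an $R$-confined solution $\psi$ such that:
\begin{itemize}
\item[(i)] $\psi(0,0)=z_0$ and $\|\psi\|_{C^2([-1,1]^2)}\le n$;
\item[(ii)] there is a set $X\subset\R$ with at most $n$ elements, with $X\cap[-\frac1n,\frac1n]=\{0\}$, and
$$
|\psi(t,x)-z_0|\ge\frac{|t|+\dist(x,X)}n\qquad\text{for }|t|\le\frac1n,\ |x|\le2R .
$$
\end{itemize}

\begin{proposition}[Emission by a point source]\label{emission}
The set $\mathcal N(z_0,R,n)$ is nowhere dense in $\mathcal E$.
\end{proposition}

\begin{proof}
Fix $G_*\in\mathcal E$ and an integer $\ell\geq2$, and let $k=3\ell+5$. Let $B$ be a smooth real function, supported in the unit disc, with integral $1$. For small $r>0$, set
$$
\delta=r^\ell,\qquad G_r(z)=\delta B\Big(\frac{z-z_0}r\Big).
$$
We claim that, for all sufficiently small $r$, we have $G_0+G_r\notin\mathcal N(z_0,R,n)$ whenever $G_0\in\mathcal E$ and $\|G_0-G_*\|_{C^{k+2}}<1$. This proves the proposition. Indeed, $G_r\to0$ in $C^{\ell-1}$ and $\ell$ is arbitrary, so every neighborhood of $G_*$ then contains a nonempty open set disjoint from $\mathcal N(z_0,R,n)$.

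Suppose that $\psi$ is an $R$-confined solution for $G=G_0+G_r$ which satisfies (i) and (ii). All constants below are independent of $r$, $G_0$ and $\psi$. Write
$$
g(\psi)=g_0(\psi)+h,\qquad g_0=\partial_{\bar z}(F_*+G_0),\qquad h=(\partial_{\bar z}G_r)(\psi).
$$
We have $|h|\lesssim\delta/r$. Let $|t|\le1/n$ and $h(t,x)\neq0$. Then $|\psi(t,x)-z_0|\le r$, so $|\psi(t,x)|>\rho$ and $|x|\le2R$. By (ii),
\begin{equation}\label{boxes}
|t|+\dist(x,X)\le nr .
\end{equation}

\emph{Upper bound.} Let $\eta=1/(2n)$. We apply Proposition~\ref{smoothing} on $[-\frac1n,-nr]$, where $h=0$, and after reflection on $[nr,\frac1n]$. We also apply it on $[-\frac1n,nr]$ with $b'=-nr$, for which \eqref{boxes} gives $[h]\lesssim\delta r^{1/2}$. We obtain, for all $\mu\geq1$,
\begin{equation}\label{threepieces}
\begin{aligned}
\|P_{>\mu}g_0(\psi)\|_{L^2(\{nr\le|t|\le\eta\}\times\R)}&\lesssim\mu^{1-k},\\
\|P_{>\mu}g_0(\psi)\|_{L^2(\{|t|\le nr\}\times\R)}&\lesssim\mu^{1-k}+\delta r^{1/2}.
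\end{aligned}
\end{equation}
Choose $\lambda\in[r^{-9/20},2r^{-9/20}]$ and let $\Phi(t,x)=K_\lambda(-t,-x)$. We subtract the two formulas of Lemma~\ref{noincoming} at the point $(0,0)$. By \eqref{past} and its reflection, the times $|t|\geq\eta$ are negligible, and
\begin{equation}\label{dark}
\int_{-\eta}^\eta\int_\R\Phi\,\big(g_0(\psi)+h\big)\,dx\,dt=O(\lambda^{-N}).
\end{equation}
Here we may replace $g_0(\psi)$ by $P_{>\lambda/4}g_0(\psi)$, because of the Fourier support of $\Phi(t)$. Since $\|\Phi(t)\|_{L^2}\lesssim\lambda^{3/2}$, \eqref{threepieces} and \eqref{dark} give
\begin{equation}\label{upper}
\Big|\int_{-\eta}^\eta\int_\R\Phi h\,dx\,dt\Big|\lesssim\lambda^{5/2-k}+\delta r\lambda^{3/2}\lesssim\delta r^{13/40}.
\end{equation}

\emph{Lower bound.} We now compute the same integral directly. On the set \eqref{boxes} we have $\lambda^2|t|\le1$. Near the points of $X\setminus\{0\}$ we also have $|x|\ge1/(2n)$, so $\Phi=O(\lambda^{-N})$ there. These points contribute $O(\lambda^{-N})$.

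By (ii), the inverse of the differential of $\psi$ at $(0,0)$ has norm at most $n$. By (i) and the inverse function theorem, $\psi$ is a diffeomorphism from a neighborhood of $(0,0)$ onto a disc centered at $z_0$, both of size depending only on $n$. Its inverse $\Psi(z)=(t(z),x(z))$ is bounded in $C^2$. The Jacobian $\mathcal J=|\det d\Psi|$ and $|\partial_{\bar z}t|=\frac12|\nabla t|$ are bounded from below. Changing variables and integrating by parts, with $dz$ the area measure, the contribution of the origin is
$$
\int_\C(\Phi\circ\Psi)\,\mathcal J\,\partial_{\bar z}G_r\,dz=-\int_\C\partial_{\bar z}\big((\Phi\circ\Psi)\mathcal J\big)\,G_r\,dz .
$$
We have $|\partial_t^i\partial_x^j\Phi|\lesssim\lambda^{2+2i+j}$. Hence, for $|z-z_0|\le r$,
$$
\partial_{\bar z}\big((\Phi\circ\Psi)\mathcal J\big)(z)=\partial_t\Phi(0,0)\,(\mathcal J\partial_{\bar z}t)(z_0)+O(\lambda^3+r\lambda^6),
$$
where
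$$
\partial_t\Phi(0,0)=-\frac{\lambda^4}{2\pi}\int_0^\infty\xi^3\chi_1(\xi)\,d\xi .
$$
The last integral is positive, $\int G_r\,dz=\delta r^2$, and $r\lambda^2\to0$. Therefore, for small $r$,
$$
\Big|\int_{-\eta}^\eta\int_\R\Phi h\,dx\,dt\Big|\gtrsim\delta r^2\lambda^4\ge\delta r^{1/5}.
$$
Since $\frac15<\frac{13}{40}$, this contradicts \eqref{upper}.
\end{proof}

The second property does not involve the dynamics. For $n\geq1$ and $\omega\in\{\pm1,\pm\ii\}$, let $\mathcal N'(n,\omega)$ be the set of $G\in\mathcal E$ for which there is a holomorphic function $\gamma$ on the unit disc, bounded by $n$, such that:
\begin{itemize}
\item[(iii)] $\rho+\frac1n\le|\gamma|\le2\rho-\frac1n$ and $\re(\omega\gamma')\ge\frac1n$ on $(-1,1)$;
\item[(iv)] the restriction of $g\circ\gamma$ to $(-1,1)$ extends continuously to a holomorphic function on the lower half of the unit disc, bounded by $n$.
\end{itemize}

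\begin{proposition}\label{arcs}
The set $\mathcal N'(n,\omega)$ is nowhere dense in $\mathcal E$.
\end{proposition}

\begin{proof}
Fix $G_*\in\mathcal E$ and $\ell\geq2$. Let $\chi\in C_c^\infty(\A,\R)$ equal $1$ near the closed annulus in (iii), and set
$$
G^\lambda(z)=\lambda^{-\ell}\chi(z)\cos\big(\lambda\re(\omega z)\big).
$$
Then $G^\lambda\to0$ in $C^{\ell-1}$. As before, it suffices to show that, for large $\lambda$, we have $G_0+G^\lambda\notin\mathcal N'(n,\omega)$ whenever $\|G_0-G_*\|_{C^{\ell+1}}<1$.

Suppose that $\gamma$ satisfies (iii) and (iv) for $G=G_0+G^\lambda$. Let $\theta=\re(\omega\gamma)$ on $(-1,1)$, fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with integral $1$, and consider
$$
S=\int g(\gamma(x))\,e^{-\ii\lambda\theta(x)}\zeta(x)\,dx .
$$
Cauchy's estimates bound all derivatives of $\gamma$ on $[-\frac12,\frac12]$ in terms of $n$. With $g_0=\partial_{\bar z}(F_*+G_0)$, we have $g(\gamma)=g_0(\gamma)-\frac12\bar\omega\lambda^{1-\ell}\sin(\lambda\theta)$. Since $\theta'\geq1/n$, integration by parts gives
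$$
|S|=\tfrac14\lambda^{1-\ell}+O(\lambda^{-\ell}).
$$
On the other hand, $\theta$ extends holomorphically to the unit disc with $|\theta|\le n$. Hence $\im\theta(x-\ii y)\le-y/(2n)$ for $|x|\le\frac12$ and $0\le y\le y_0$, where $y_0\in(0,\frac12)$ depends only on $n$. Let $\tilde\zeta(x+\ii y)$ be a smooth extension of $\zeta$, supported in $|x|<\frac12$, $|y|<y_0$, with $\bar\partial\tilde\zeta=O(|y|^\ell)$. By (iv) and Stokes' formula,
$$
|S|\lesssim\int_0^{y_0}y^\ell e^{-\lambda y/(2n)}\,dy\lesssim\lambda^{-\ell-1}.
$$
The two estimates are uniform in $G_0$ and $\gamma$, and they are incompatible for large $\lambda$.
\end{proof}

\section{Classification of confined solutions}\label{secclass}

We can now combine the two generic properties with the holomorphy of $\psi$.

A smooth function defined near $x_0\in\R$ will be called \emph{upper} (respectively \emph{lower}) if it extends continuously to a holomorphic function on a small upper (respectively lower) half-disc centered at $x_0$. Each of the two classes is stable under sums, products, and division by an element which does not vanish at $x_0$. A function which is both upper and lower is real analytic near $x_0$, by Morera's theorem. A real valued upper function is real analytic near $x_0$, by the Schwarz reflection principle. Finally, a smooth function in $H^{-N}_+$ is upper, the extension being its Poisson integral.

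\begin{proof}[Proof of Theorem~\ref{class}]
Let $G$ lie outside the closures of all the sets $\mathcal N'(n,\omega)$ and $\mathcal N(z_0,R,n)$, where $z_0\in\A$ has rational coordinates. By Propositions \ref{emission} and \ref{arcs} and Baire's theorem, these $G$ form a dense $G_\delta$ subset of $\mathcal E$. Let $\psi$ be a confined solution. It is smooth by Corollary~\ref{Cinfty}.

\emph{Step 1: the Jacobian of $\psi:\R^2\to\C$ vanishes on $\psi^{-1}(\A)$.}
Otherwise, after a translation in time, $\psi$ is a diffeomorphism from a nonempty open set $U\subset\{|t|<\frac12\}$ onto an open subset of $\A$. The solution is $R$-confined for some $R$. By Sard's theorem, the critical values of $\psi$ on $[-1,1]\times[-2R,2R]$ form a compact null set. Choose $z_0\in\psi(U)$ outside this set, with rational coordinates. As $|z_0|>\rho$, all preimages of $z_0$ in the strip $|t|\le1$ lie in this rectangle. They are nondegenerate, hence finite in number.

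Translate the preimage which lies in $U$ to the origin. The new solution, still called $\psi$, is $R'$-confined for some $R'$. Let $X=\{x:\psi(0,x)=z_0\}$. For small $t_1>0$, the zeros of $\psi-z_0$ in the strip $|t|\le t_1$ are exactly the points of the finite set $\{0\}\times X$, and they are nondegenerate. Thus $|\psi-z_0|/(|t|+\dist(x,X))$ is bounded from below for $|t|\le t_1$, $|x|\le2R'$. So (i) and (ii) hold for large $n$, and $G\in\mathcal N(z_0,R',n)$. This is a contradiction.

\emph{Step 2: $\partial_t\psi$ is proportional to $\partial_x\psi$.}
Consider the open set $\mathcal O=\{t:\sup_x|\psi(t,x)|>\rho\}$. If it is empty, then $g(\psi)=0$, and $\psi$ is a free wave with $|\psi|\le\rho$. Assume that it is not empty, and let $t_0\in\mathcal O$. Since $|\psi(t_0,x)|\le\rho$ for large $|x|$, there is $x_0$ such that $\psi(t_0,x_0)\in\A$ and $\psi_x(t_0,x_0)\ne0$. By Step 1, the function $b=-\psi_t/\psi_x$ is smooth and real valued near $(t_0,x_0)$.

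Let $W=\Pi g(\psi)$ and $\widetilde W=g(\psi)-W$. At time $t_0$, Corollary~\ref{Cinfty} shows that all partial derivatives of $\psi$ and $W$ are upper functions of $x$, and that all partial derivatives of $\widetilde W$ are lower. Hence $b(t_0,\cdot)$ and $b_t(t_0,\cdot)$ are real valued and upper, so they are real analytic near $x_0$. Since $b$ is real and $\psi_t+b\psi_x=0$, we also have $g(\psi)_t+b\,g(\psi)_x=0$. In other words,
$$
Y:=W_t+bW_x=-\big(\widetilde W_t+b\widetilde W_x\big).
$$
So $Y(t_0,\cdot)$ is both upper and lower, and it is real analytic near $x_0$.

Set $v=\psi_x$ and $\mathcal Lf=f_t+(bf)_x$. Differentiating $\psi_t+b\psi_x=0$ gives $\mathcal Lv=0$, and therefore
$$
\mathcal L(bv)=(b_t+bb_x)v,\qquad\mathcal L(v_x)=-(b_xv)_x .
$$
Equation \eqref{eq} reads $W_x=bv-\ii v_x$, and $\mathcal L(W_x)=Y_x$. Consequently,
\begin{equation}\label{ode}
\ii b_xv_x+(b_t+bb_x+\ii b_{xx})\,v=Y_x .
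\end{equation}
Suppose that $b_x(t_0,x_1)\neq0$ at some point $x_1$ close to $x_0$. At time $t_0$, \eqref{ode} is a linear differential equation for $v$ with analytic coefficients, regular near $x_1$. So $v$, $\psi$ and $W$ are real analytic in $x$ near $x_1$, and $g(\psi)=W+\widetilde W$ is lower there. For small $\varepsilon>0$, the function $\gamma(w)=\psi(t_0,x_1+\varepsilon w)$ then satisfies (iii) and (iv) for some $\omega$ and $n$. This contradicts the choice of $G$.

Thus $b(t_0,\cdot)$ equals a real constant $c(t_0)$ near $x_0$. At time $t_0$, the function $\psi_t+c(t_0)\psi_x$ belongs to $H^{-2}_+$ and vanishes on an interval. By analytic continuation, it vanishes identically.

\emph{Step 3: conclusion.}
We have shown that $\psi_t+c(t)\psi_x=0$ on $\mathcal O\times\R$. The function $c$ is smooth, being locally equal to $-\psi_t/\psi_x$ at a fixed point $x$. On a connected component of $\mathcal O$, all the functions $\psi(t)$ are therefore translates of one function $Q\neq0$. The quantity $\|(|\psi(t)|-\rho)_+\|_{L^2}$ is continuous on $\R$, and it is a positive constant on this component. So the component is closed, and equals $\R$. Finally, \eqref{eq} gives $DQ+c(t)Q=\Pi g(Q)$ for every $t$. Hence $c$ is constant and $\psi$ is a traveling wave.
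\end{proof}

\section{Soliton resolution}\label{secres}

In this section we prove Theorem~\ref{main}. We first translate Theorem~\ref{class} into a statement on invariant measures. We then observe that this statement defines a $G_\delta$ set of potentials. We need to know that the mass moves with bounded average speed.

\begin{lemma}\label{mass}
Let $F\in C_c^\infty(\C\setminus\{0\},\R)$, and let $\psi$ be a bounded solution on $\R$. Then $\|\psi(t)\|_{L^2}$ is constant. Moreover there is $C$ such that, for all $s,t\in\R$, $a\geq0$ and $L\geq1$,
\begin{equation}\label{speed}
\int_{|x|\ge a+L}|\psi(t)|^2dx\le\int_{|x|\ge a}|\psi(s)|^2dx+\frac{C|t-s|}L .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be real, with $\chi'\in C_c^\infty(\R)$. We have $g(\psi)\in L^\infty(\R,H^{1/2})$. Differentiating $\int\chi|P_{\le\lambda}\psi|^2dx$ and letting $\lambda\to\infty$, we get
$$
\frac d{dt}\int\chi|\psi|^2dx=-2\re\langle D\psi,\chi'\psi\rangle+2\re\langle g(\psi),\chi\psi_x\rangle+2\re\langle g(\psi),[\Pi\partial_x,\chi]\psi\rangle .
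$$
The second term equals $-\int\chi'F(\psi)\,dx$. This is the chain rule if $\psi$ is replaced by $P_{\le\lambda}\psi$, and we can pass to the limit since $g(P_{\le\lambda}\psi)\rightharpoonup g(\psi)$ in $H^{1/2}$. By Calder\'on's inequality $\|[|D|,\chi]\|_{L^2\to L^2}\lesssim\|\chi'\|_{L^\infty}$ \cite{Calderon}, the right-hand side is $O(\|\chi'\|_{L^\infty}+\|\chi''\|_{L^\infty})$. We conclude by taking $\chi=1$, and then a cutoff at scale $L$.
\end{proof}

For an integer $A\geq1$, let $\mathcal K_A$ be the set of $\varphi\in C(\R,L^2_+)$ such that
$$
\|\varphi(t)\|_{H^{1/2}}\le A,\qquad\|\varphi(t)-\varphi(s)\|_{H^{-2}}\le A|t-s|\qquad(s,t\in\R).
$$
By the theorems of Rellich and Ascoli, $\mathcal K_A$ is compact in $C_{\rm loc}(\R,L^2_{\rm loc})$. We fix a metric for this topology. The translations $\tau_{t,x}\varphi=\varphi(t+\cdot,x+\cdot)$ define a continuous action of $\R^2$. Equation \eqref{eq} passes to the limit when $\varphi_n\to\varphi$ in $\mathcal K_A$ and $F_n\to F$ in $\mathcal Y_q$, because the nonlinear terms are bounded in $L^2$ and converge in $L^2_{\rm loc}$.

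Let $\mathcal W\subset\mathcal K_A$ be the set of functions of the form $Q(x-ct)$, including $0$. It does not depend on $F$, and it is closed. Indeed, suppose that $\partial_t\varphi_n+c_n\partial_x\varphi_n=0$ and $\varphi_n\to\varphi$. If $(c_n)$ has a bounded subsequence, then $\varphi\in\mathcal W$. Otherwise $\partial_x\varphi=0$, so $\varphi=0$.

We set $m(\varphi)=\int_0^1|\varphi(0,x)|^2dx$, so that $\int_\R m(\tau_{t,x}\varphi)\,dx=\|\varphi(t)\|_{L^2}^2$. By compactness, every $\Theta\in C_c(\mathcal K_A\setminus\{0\})$ satisfies
\begin{equation}\label{cover}
|\Theta|\le C\sum_im\circ\tau_{t_i,x_i}
\end{equation}
for finitely many points $(t_i,x_i)$.

\begin{definition}
We denote by $\mathcal M(F,A)$ the set of positive Radon measures $\nu$ on $\mathcal K_A\setminus\{0\}$ which are invariant under all $\tau_{t,x}$, are supported on solutions of \eqref{eq}, and satisfy $\int m\,d\nu\le A^2$.
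\end{definition}

\begin{proposition}\label{measures}
Let $F=F_*+G$ satisfy the conclusion of Theorem~\ref{class}. Then every $\nu\in\mathcal M(F,A)$ is supported in $\mathcal W$.
\end{proposition}

\begin{proof}
We use the usual construction of a Palm measure. Let $\mathcal I$ be the $\sigma$-algebra of Borel sets which are invariant under the space translations $\tau_{0,x}$, and let $\mathbb P$ be the finite measure $m\,\nu$ restricted to $\mathcal I$. On the support of $\nu$, the mass $M(\varphi)=\|\varphi(t)\|_{L^2}^2$ is positive and independent of $t$, by Lemma~\ref{mass}. For $E\in\mathcal I$, the invariance of $\nu$ gives
\begin{align*}
\mathbb P(\tau_{1,0}^{-1}E)=\int_Em(\tau_{-1,0}\varphi)\,d\nu
&=\int_\R\int_E\frac{m(\tau_{-1,0}\varphi)\,m(\tau_{0,y}\varphi)}{M(\varphi)}\,d\nu\,dy\\
&=\int_\R\int_E\frac{m(\tau_{-1,-y}\varphi)\,m(\varphi)}{M(\varphi)}\,d\nu\,dy=\mathbb P(E).
\end{align*}
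So $\tau_{1,0}$ preserves $\mathbb P$. Moreover, if $\mathbb P(E)=0$, then $\int_EM\,d\nu=\int_\R\int_Em\circ\tau_{0,y}\,d\nu\,dy=0$, so $\nu(E)=0$.

For rational $L,\varepsilon>0$, let $E_{L,\varepsilon}\in\mathcal I$ be the set of $\varphi$ such that $\varphi(0)$ has mass less than $\varepsilon$ outside some interval of length $L$. For each $\varepsilon$, these sets cover $\mathcal K_A\setminus\{0\}$. By Birkhoff's theorem, $\nu$-almost every $\varphi$ has the following property. For every $\varepsilon>0$ there is $L$ such that the integers $n$ with $\tau_{n,0}\varphi\in E_{L,\varepsilon}$ have a positive density, both as $n\to+\infty$ and as $n\to-\infty$. We call these integers return times. As the densities exist and are positive, the gaps between consecutive return times are $o(|n|)$.

Fix such a solution $\varphi$, with mass $M$. We show that it is confined. By \eqref{speed} with $s=0$, there is $V\geq1$ such that $\varphi(t)$ has mass more than $M/2$ in $|x|\le V|t|$ for all large $|t|$. Let $\varepsilon<M/2$. At a large return time $n$, the corresponding interval of length $L$ also carries mass more than $M/2$. So it meets $[-V|n|,V|n|]$, and
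$$
\int_{|x|\ge V|n|+L}|\varphi(n)|^2dx<\varepsilon .
$$
For large $|t|$, choose a return time $n$ with $|n|\le|t|$ and $|t-n|=o(|t|)$. We apply \eqref{speed} between $n$ and $t$, with a cutoff at scale $|t|/2$, and obtain
$$
\int_{|x|\ge(V+1)|t|}|\varphi(t)|^2dx\le\varepsilon+o(1).
$$
Since $V$ does not depend on $\varepsilon$, the solution $\varphi$ is confined.

At return times, $\|\varphi(n)\|_{L^4}$ is bounded from below. A free wave with datum in $H^{1/2}$ tends to $0$ in $L^4$, by the dispersive estimate and density. So $\varphi$ is not a free wave, and Theorem~\ref{class} gives $\varphi\in\mathcal W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: the set $\mathcal G$.} For $k\geq1$, the function $\Theta_k=(\dist(\cdot,\mathcal W)-\frac1k)_+$ belongs to $C_c(\mathcal K_A\setminus\{0\})$. Define
$$
\mathcal U_{A,k}=\Big\{F\in\mathcal X:\int\Theta_k\,d\nu<\frac1k\ \text{ for all }\nu\in\mathcal M(F,A)\Big\},\qquad\mathcal G=\bigcap_{A,k\ge1}\mathcal U_{A,k}.
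$$
We claim that $\mathcal U_{A,k}$ is open. Let $F_n\to F$ in $\mathcal X$, and let $\nu_n\in\mathcal M(F_n,A)$ satisfy $\int\Theta_k\,d\nu_n\geq1/k$. By \eqref{cover}, the measures $\nu_n$ are uniformly bounded on compact sets. A subsequence converges vaguely to an invariant measure $\nu$, with $\int m\,d\nu\le A^2$ and $\int\Theta_k\,d\nu\ge1/k$. Each point of its support is a limit of points of the supports of the $\nu_n$, so it solves \eqref{eq} with potential $F$. Thus $\nu\in\mathcal M(F,A)$ and $F\notin\mathcal U_{A,k}$, which proves the claim.

By Theorem~\ref{class} and Proposition~\ref{measures}, every $F_*\in C_c^\infty(\C\setminus\{0\},\R)$ is a limit in $\mathcal X$ of elements of $\mathcal G$. Hence $\mathcal G$ is a dense $G_\delta$ set. Since $\Theta_k$ increases with $k$,
\begin{equation}\label{zero}
\int\Theta_k\,d\nu=0\qquad\text{for all }F\in\mathcal G,\ \nu\in\mathcal M(F,A),\ k\ge1 .
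\end{equation}

\emph{Step 2: the set $\mathcal B$.} Let $F\in\mathcal G$ and let $\psi$ be a bounded solution on $[0,\infty)$. We set $\psi(t)=\psi(0)$ for $t<0$, so that $\psi\in\mathcal K_A$ for some $A$. For $T>1$, define a measure $\nu_T$ on $\mathcal K_A\setminus\{0\}$ by
$$
\int\Theta\,d\nu_T=\frac1T\int_{\sqrt T}^T\int_\R\Theta(\tau_{t,x}\psi)\,dx\,dt .
$$
We have $\int m\,d\nu_T\le A^2$. For $\Theta\in C_c(\mathcal K_A\setminus\{0\})$, the inner integral is bounded uniformly in $t$, by \eqref{cover}. So the family $(\nu_T)$ is vaguely relatively compact, and each limit point as $T\to\infty$ is invariant under all $\tau_{t,x}$. The support of such a limit consists of limits of sequences $\tau_{t_n,x_n}\psi$ with $t_n\to\infty$, and these limits solve \eqref{eq} on $\R$. Every limit point therefore belongs to $\mathcal M(F,A)$. By \eqref{zero}, $\int\Theta_k\,d\nu_T\to0$ for each $k$.

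Consider the bounded lower semicontinuous function
$$
d(t)=\sup_{x\in\R}\dist(\tau_{t,x}\psi,\mathcal W).
$$
As $y\to0$, $\tau_{0,y}$ tends to the identity uniformly on $\mathcal K_A$. So there is $c_k>0$ such that $d(t)>3/k$ implies $\int_\R\Theta_k(\tau_{t,x}\psi)\,dx\ge c_k$. Hence each set $\{t\geq0:d(t)>3/k\}$ has density zero. By the usual diagonal argument, there is a set $\mathcal B$ of density zero such that $d(t)\to0$ as $t\to\infty$ outside $\mathcal B$.

\emph{Step 3: the decomposition.} We use the standard profile decomposition with respect to translations; see \cite{GerardProfile,HK} for the method. It states that a bounded sequence $(f_n)$ in $H^{1/2}(\R)$ has a subsequence with the following property. There are finitely or countably many sequences $(x_{j,n})_n$, with $|x_{j,n}-x_{k,n}|\to\infty$ for $j\neq k$, such that $f_n(\cdot+x_{j,n})\rightharpoonup Q_j\ne0$ and \eqref{resolution} holds with $f_n$ in place of $\psi(t_n)$. It is obtained by removing successively the largest weak limits of translates. The squared $H^{1/2}$ norms decouple, and the remainder is controlled by Rellich's theorem and the inequality
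$$
\|f\|_{L^p}^p\lesssim\|f\|_{H^{1/2}}^2\,\sup_{y\in\R}\|f\|_{L^p(y,y+1)}^{p-2}.
$$
We apply this to $f_n=\psi(t_n)$, where $t_n\to\infty$ outside $\mathcal B$. After a diagonal extraction, $\tau_{t_n,x_{j,n}}\psi$ converges in $\mathcal K_A$, for each $j$, to a solution $\varphi_j$ of \eqref{eq} with $\varphi_j(0)=Q_j$. Since $d(t_n)\to0$, we have $\varphi_j\in\mathcal W$. Thus $\varphi_j(t,x)=Q_j(x-c_jt)$, where $(Q_j,c_j)$ solves \eqref{tw}. This completes the proof.
\end{proof}

\section{Appendix}

The following lemma is a one-sided version of the inhomogeneous smoothing estimate of Kenig, Ponce and Vega \cite{KPV}. The operator $T_a$ was defined in Section~\ref{secfar}.

\begin{lemma}\label{volterra}
Let $I=[a,b]$, and let $f\in L^2(I\times\R)$ have spatial Fourier transform supported in $|\xi|\ge\lambda$. Then, for almost every $x$,
$$
\|T_af(\cdot,x)\|_{L^2(I)}\le2\int_x^\infty\|f(\cdot,y)\|_{L^2(I)}\,dy+E(x),
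$$
where $\|E\|_{L^2(\R)}\le2\min(\lambda^{-1},|I|^{1/2})\,\|f\|_{L^2(I\times\R)}$.
\end{lemma}

\begin{proof}
We may assume $a=0$. Extend $f$ by zero outside $I$, and let $\gamma=1/|I|$. Then $v=T_0f$ vanishes for $t<0$, is bounded in $H^{-1}$, and solves $\partial_tv=\ii D^2v-\partial_x\Pi f$. For $\tau\in\R$, let $\omega$ be the square root of $\tau-\ii\gamma$ with $\re\omega>0$ and $\im\omega<0$. The space-time Fourier transform of $e^{-\gamma t}v$ is that of $e^{-\gamma t}f$ multiplied by
$$
\frac{\xi\,\mathbf 1_{\xi>0}}{\xi^2-\omega^2}=\frac1{2(\xi-\omega)}+\frac1{2(|\xi|+\omega)} .
$$
For fixed $\tau$, the first multiplier is the convolution in $x$ with $-\frac\ii2e^{\ii\omega x}\mathbf 1_{x<0}$, whose modulus is at most $\frac12\mathbf 1_{x<0}$. By Minkowski's inequality and Plancherel's theorem in $t$, its contribution to $\|e^{-\gamma t}v(\cdot,x)\|_{L^2}$ is at most $\frac12\int_x^\infty\|f(\cdot,y)\|_{L^2(I)}dy$. Since $\re\omega>0$, we have $||\xi|+\omega|\ge\max(|\xi|,\sqrt\gamma)$. So the second multiplier is bounded by $\frac12\min(\lambda^{-1},|I|^{1/2})$ for $|\xi|\geq\lambda$. We conclude using $e^{\gamma t}\le e<4$ on $I$.
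\end{proof}

Finally, we check that Theorem~\ref{main} applies to all finite energy data when $q=4$. The compactness argument is classical; compare \cite{GV}.

\begin{lemma}\label{existence}
Let $\mathcal X$ be admissible with $q=4$, let $F\in\mathcal X$ and $\psi_0\in H^{1/2}_+$. Then \eqref{eq} has a bounded solution on $\R$ with $\psi(0)=\psi_0$.
\end{lemma}

\begin{proof}
Choose $F_n\in C_c^\infty(\C\setminus\{0\},\R)$ converging to $F$ in $\mathcal Y_4$. For every $\varepsilon>0$, we have $|F_n(z)|\le\varepsilon|z|^4+C_\varepsilon|z|^2$ uniformly in $n$. Let $\Pi_n=\mathbf 1_{[0,n]}(D)$. The problem
$$
\partial_t\psi_n=\ii D^2\psi_n-\partial_x\Pi_n(\partial_{\bar z}F_n)(\psi_n),\qquad\psi_n(0)=\Pi_n\psi_0,
$$
is a differential equation on $\Pi_nL^2$ with a globally Lipschitz right-hand side. It conserves $\|\psi_n\|_{L^2}$ and $\langle D\psi_n,\psi_n\rangle-\int F_n(\psi_n)\,dx$. We have $\|f\|_{L^4}^4\lesssim\|f\|_{L^2}^2\langle Df,f\rangle$ on $H^{1/2}_+$. Taking $\varepsilon$ small, we see that $\psi_n$ is bounded in $L^\infty(\R,H^{1/2})$. Hence all the $\psi_n$ lie in one set $\mathcal K_A$, and any limit point is a bounded solution with datum $\psi_0$.
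\end{proof}

\end{document}
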